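\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\title[Iterative differential Galois groups modulo $p$]{Iterative differential Galois groups modulo $p$:\\ The conjecture of Matzat and van der Put}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12H05; Secondary 12H25, 14F10, 34M15}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\dd{\partial}
\def\pp{\mathfrak{p}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\YY{\mathcal{Y}}
\def\UU{\mathcal{U}}
\def\MM{\mathcal{M}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\GG{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\DD{\mathcal{D}}
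\def\Z{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\begin{abstract}
This paper proves a conjecture of Matzat and van der Put: if the reductions of a linear differential equation modulo almost all primes are iterative differential equations with a fixed finite Galois group, then this is also the Galois group of the equation. Esnault and Kisin proved it for connections on projective varieties. We allow arbitrary singularities, and we need only infinitely many primes. The result follows from a comparison that holds for all Galois groups, finite or not: for each $d$ and all large primes of iterative reduction, the iterative Galois group and the reduction of the differential Galois group satisfy the same polynomial equations of degree at most $d$. In addition, we prove the conjecture for reductions taken along arbitrary lattices, and for logarithmic differential equations on arbitrary connected algebraic groups.
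\end{abstract}

\maketitle

\section{Introduction}

The arithmetic theory of differential equations asks how much of an equation defined over a number field can be read from its reductions modulo primes. Its central problem is the conjecture of Grothendieck, which says that a linear equation has a finite Galois group as soon as almost all its $p$-curvatures vanish. Katz proved it for Picard--Fuchs equations \cite{Katz2} and extended it to a conjectural description of the Lie algebra of any differential Galois group \cite{Katz3}. The case of a solvable group was settled by D.~and G.~Chudnovsky \cite{Chud}, Andr\'e \cite{Andre} and Bost \cite{Bost}.

A derivation in characteristic $p$ has too many constants to give a satisfactory Galois group, but an iterative derivation does not have this defect. Matzat and van der Put developed the corresponding Picard--Vessiot theory in \cite{MvdP}, and they closed their paper with a variant of Grothendieck's conjecture. Consider a system $y'=Ay$ over $k(x)$, with $k$ a number field, and define matrices $A_n$ by $y^{(n)}/n!=A_ny$. When all the $A_n$ can be reduced modulo a prime $\pp$, their reductions form an iterative differential equation, which has a Galois group $G_\pp$. The conjecture states that if this happens for almost all $\pp$, and $G_\pp$ is always the same finite group, then that group is the differential Galois group of the system.

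Esnault and Kisin \cite{EK} proved the conjecture for connections on projective varieties. They deduced it from an isotriviality theorem which asks only that the reductions carry some iterative structure, together with a coprimality condition on the orders of the groups. To our knowledge the case of equations with singular points, which is the original one, has remained open. A hypothesis of that kind cannot be enough there without proving Grothendieck's conjecture itself. Indeed, a system over $k(x)$ with vanishing $p$-curvature has a basis of rational solutions modulo $\pp$, so it always carries an iterative structure with trivial Galois group. What can fail is that the zeros and poles of these solutions stay bounded as $\pp$ varies.

This article proves the conjecture by using the fact that the iterative structure comes from characteristic zero. At a singular point, an iterative module has exponents in $\Z_p$, rather than in $\Z/p\Z$ \cite{Gieseker}\cite{MvdP}\cite{Kindler}. For the reduction of a connection these are the characteristic zero exponents themselves. The Fuchs relation for an iterative submodule then holds in $\Z_p$, so it determines the degree of the submodule exactly, and this degree is bounded independently of $\pp$. Bounding the degree of a submodule through its exponents is a classical device in characteristic zero \cite[Chapter 4]{vdPS}. The idea of approximating a Galois group by its equations of bounded degree appears in \cite{Hrushovski}.

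In section \ref{Section:Reductions} we define iterative primes (Definition \ref{def:iterative}) and collect the known results that we need. In section \ref{Section:Limit} we bound the degrees of iterative submodules (Lemma \ref{lem:degree}) and prove that, on any smooth variety, the differential Galois group is the limit of the groups $G_\pp$ (Theorem \ref{th:limit}).

In section \ref{Section:Conjecture} we obtain the conjecture in a strong form, where one large prime suffices (Theorem \ref{th:conjecture}). We also treat groups $G_\pp$ of unbounded order that are solvable or have order prime to $p$ (Corollary \ref{cor:laws}). We then show that the conjecture stays true if the equation may be reduced in a different basis at each prime (Theorem \ref{th:lattices}).

Finally, in section \ref{Section:Nonlinear}, we prove it for logarithmic differential equations on connected algebraic groups that need not be linear (Theorem \ref{th:nonlinear}). We do not prove that iterative reduction at almost all primes implies finiteness with no hypothesis on the groups $G_\pp$. That statement is a special case of Grothendieck's conjecture.

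The reader is expected to know Picard--Vessiot theory in its Tannakian form and the basic theory of regular singular connections.

\section{Iterative reductions: Definitions and known facts}\label{Section:Reductions}

Let $k$ be a number field and $O$ its ring of integers with some integer $N$ inverted. By \emph{almost all} primes we mean all but finitely many. Our statements are not affected by replacing $k$ with a finite extension or $N$ with a multiple, and we will do both freely. For a prime $\pp$ of $O$ we write $p$ for its residue characteristic, $O_\pp$ for the local ring, $\varpi$ for a uniformizer and $\kappa$ for an algebraic closure of the residue field. A subscript $\kappa$ denotes base change to $\kappa$.

Let $X$ be a smooth, geometrically connected, quasi-projective variety over $k$ with a point $x_0\in X(k)$. Let $M$ be a vector bundle of rank $r$ on $X$ with an integrable connection $\nabla$, and let $V$ be its fibre at $x_0$. We fix models $\XX$ and $\MM$ of these data over $O$, with $\XX$ smooth and with geometrically connected fibres. We write $\DD$ for the sheaf of all differential operators of $\XX$ over $O$, or of one of its fibres. In \'etale coordinates it is generated over $\OO$ by the divided derivatives $\dd^{(n)}=\dd^n/n!$.

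\begin{definition}\label{def:iterative}
A prime $\pp$ is \textbf{iterative} for $M$ if the action of $\DD$ on $M$, given by the operators $\nabla(\dd)^n/n!$, preserves $\MM\otimes O_\pp$. In that case the $\DD$-module $\MM_\kappa$ on $\XX_\kappa$ is called the \textbf{iterative reduction} of $M$ at $\pp$.
\end{definition}

Changing the models affects only finitely many primes. Let $R_\pp\subset k(X)$ be the local ring of $\XX$ at the generic point of its fibre over $\pp$. We will often use the following consequence of normality:
\begin{equation}\label{eq:normal}
\parbox{0.84\textwidth}{\emph{A local section of a vector bundle on a smooth model over $O_\pp$ is regular if it is regular on the generic fibre and at the generic point of the special fibre.}}
\end{equation}
In particular, iterativity can be tested over $R_\pp$. For a system $y'=Ay$ over $k(x)$, the ring $R_\pp$ is the valuation ring of the Gauss norm, and $\pp$ is iterative exactly when all the matrices $A_n$ have entries in $R_\pp$.

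Since $\nabla(\dd)^p=p!\,\dd^{(p)}$, the $p$-curvature vanishes at an iterative prime.

\begin{definition}
A \textbf{construction} is a functor $W$ built from direct sums, tensor products, duals, symmetric powers and exterior powers.
\end{definition}

A prime that is iterative for $M$ is iterative for every $W(M)$. It is also iterative for the pullback of $M$ along any morphism of models.

Let $G\subset\GL(V)$ be the differential Galois group of $M$ over $\bar k$, which we may assume to be defined over $k$. A subspace of $W(V)_{\bar k}$ is $G$-stable if and only if it is the fibre at $x_0$ of a subconnection of $W(M)_{\bar k}$. We let $\GG$ be the closure of $G$ in the general linear group of the fibre of $\MM$ at $x_0$. The parallel theory in characteristic $p$ is the following.

\begin{fact}\label{fact:galois}
Let $E$ be a vector bundle with a $\DD$-module structure on a smooth connected variety $Y$ over $\kappa$, and let $y_0\in Y(\kappa)$.
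\begin{enumerate}
\item There is a reduced algebraic group $\Gamma\subset\GL(E(y_0))$ such that the $\Gamma$-stable subspaces of any $W(E(y_0))$ are the fibres of the $\DD$-submodules of $W(E)$.
\item $\Gamma$ is the Galois group of the iterative Picard--Vessiot extension of $\kappa(Y)$ defined by $E$. If it is finite, then $E$ becomes trivial on a connected \'etale cover of $Y$ with group $\Gamma$.
\item Let $E_m$ be the sheaf of sections of $E$ killed by all operators of order less than $p^m$ that kill $1$. Then $E=\OO\otimes_{\OO^{p^m}}E_m$, and the functor $E\mapsto E_m$ is exact.
\end{enumerate}
\end{fact}
\begin{proof}
See \cite{MvdP}, \cite{dS1} and \cite{Kindler} for (1) and (2). Part (3) is Katz's form of Cartier descent \cite[Theorem 1.3]{Gieseker}.
\end{proof}

For an iterative prime $\pp$, we denote by $G_\pp\subset\GL(V_\kappa)$ the Galois group of $\MM_\kappa$, and we identify it with its group of $\kappa$-points.

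We need two results on $p$-curvatures.

\begin{fact}\label{fact:katz}
Suppose that $X$ is a curve. If the $p$-curvature of $M$ is nilpotent at infinitely many primes, then $M$ is regular singular. If it is nilpotent at almost all primes, then the exponents of $M$ are rational.
\end{fact}
\begin{proof}
See Theorem 13.0 of \cite{Katz1} and its proof, or \cite[Chapter III]{DGS}.
\end{proof}

\begin{fact}\label{fact:bost}
Let $H$ be an algebraic group over $k$ whose identity component is solvable. An integrable connection on a principal $H$-bundle over $X$ whose $p$-curvature vanishes at almost all primes becomes trivial on a finite cover. In particular, if almost all $p$-curvatures of $M$ vanish and $G^0$ is solvable, then $G$ is finite.
\end{fact}
\begin{proof}
See \cite[Theorem 2.9]{Bost}, where $H$ is not assumed to be affine, and \cite{Andre}.
\end{proof}

\section{The Galois group is the limit of the iterative ones}\label{Section:Limit}

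This section is devoted to the following comparison.

\begin{theorem}\label{th:limit}
Let $d\geq1$. For almost all iterative primes $\pp$ we have $G_\pp\subset\GG(\kappa)$, and every polynomial of degree at most $d$ on $\End(V_\kappa)$ that vanishes on $G_\pp$ vanishes on $\GG(\kappa)$.
\end{theorem}

The inclusion is a form of a known specialization property \cite{dS2}, and the content of the theorem is the second assertion. There is nothing to prove unless infinitely many primes are iterative, so we assume this throughout the section. It does not force $G$ to be finite:

\begin{example}
For the equation $y'=(\sqrt2/x)\,y$ we have $A_n=\binom{\sqrt2}{n}x^{-n}$. Every prime at which $\sqrt2$ lies in $\Z_p$ is iterative, and $G$ is the multiplicative group.
\end{example}

\subsection{An exact Fuchs relation}

We start with a remark on binomial coefficients.

\begin{lemma}\label{lem:binomial}
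Let $\alpha$ lie in the completion $k_\pp$.
\begin{enumerate}
\item If $\binom{\alpha}{n}$ is integral for all $n$, then $\alpha\in\Z_p$.
\item If $\alpha,\beta\in\Z_p$ and $\binom{\alpha}{n}\equiv\binom{\beta}{n}\pmod p$ for all $n<p^m$, then $\alpha\equiv\beta\pmod{p^m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize the valuation by $v(p)=1$. If $\alpha\notin\Z_p$, there is $m\geq1$ such that $v(\alpha-j)\leq m$ for all $j\in\Z$. For each $i\geq1$, the integers $j$ with $v(\alpha-j)>i-1$ lie in a single class modulo $p^i$. Hence, for $n=p^{m+1}$,
\[\sum_{0\leq j<n}v(\alpha-j)\leq p^m+\dots+p=v(n!)-1,\]
and $\binom{\alpha}{n}$ is not integral. This proves (1). For (2), recall that by Lucas's theorem $\binom{\alpha}{p^i}$ is congruent modulo $p$ to the $i$th digit of $\alpha$.
\end{proof}

Suppose now that $X$ is a curve. Let $\bar X$ be its smooth compactification, and assume that $S=\bar X\setminus X$ consists of rational points. By fact \ref{fact:katz}, $M$ extends to a vector bundle $\bar M$ on $\bar X$ with a logarithmic connection. We may assume that these objects have models $\bar\XX$ and $\bar\MM$ over $O$, with $\bar\XX$ smooth and projective, and that $S$ extends to a union of disjoint sections with complement $\XX$. We may also assume that, for each $s\in S$, the residue $\Res_s$ is upper triangular in some basis of the fibre of $\bar\MM$ along $s$. Call its diagonal entries $\alpha_{s,1},\dots,\alpha_{s,r}$, and put
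\[\Delta=\Z\cap\Big\{-\sum_{s\in S}\alpha_{s,j(s)}\ :\ j\colon S\to\{1,\dots,r\}\Big\}.\]
This is a finite set, and it does not depend on any prime.

\begin{lemma}\label{lem:degree}
Let $\pp$ be iterative, and let $L$ be a line subbundle of $\bar\MM_\kappa$ whose restriction to $\XX_\kappa$ is a $\DD$-submodule. Then $\deg L\in\Delta$.
\end{lemma}
\begin{proof}
Let $s\in S$. Choose an affine neighbourhood $\UU\subset\bar\XX\otimes O_\pp$ of the section $s$ that meets no other point of $S$, with an \'etale coordinate $t$ whose zero locus is $s$. Put $\theta=t\dd_t$ and
\[\theta_n=t^n\dd_t^{(n)}=\frac{\theta(\theta-1)\cdots(\theta-n+1)}{n!}.\]
The operator $\theta_n$ preserves $\bar M$ on the generic fibre of $\UU$, because $\theta$ does. It preserves $\bar\MM$ at the generic point of the special fibre, because $\pp$ is iterative. By \eqref{eq:normal} it preserves $\bar\MM$ on $\UU$.

We have the Leibniz rule $\theta_n(gu)=\sum_i\theta_i(g)\theta_{n-i}(u)$, and $\theta_i(t^e)=\binom{e}{i}t^e$. So $\theta_n$ also preserves $t\bar\MM$, and it acts on $\bar\MM/t\bar\MM$ as $\binom{\Res_s}{n}$. This is a triangular matrix with diagonal entries $\binom{\alpha_{s,j}}{n}$, which therefore lie in $O_\pp$. By lemma \ref{lem:binomial}, every $\alpha_{s,j}$ belongs to $\Z_p$.

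The subbundle $L$ is saturated and generically stable under the $\theta_n$, so it is stable under them. Its fibre at $s$ is then a common eigenline for the reductions of the matrices $\binom{\Res_s}{n}$. Looking at the last nonzero coordinate of a generator of this line, we find an index $j(s)$ such that, with $\beta_s=\alpha_{s,j(s)}$,
\begin{equation}\label{eq:eigen}
\theta_n\text{ acts on the fibre of $L$ at $s$ by }\binom{\beta_s}{n}\text{ for all }n.
\end{equation}

Now fix $m\geq1$. By part (3) of fact \ref{fact:galois}, $L$ has a nonzero rational section $w$ that is killed by all operators of order less than $p^m$ that kill $1$. Let $x$ be a closed point of $\bar\XX_\kappa$ and $t$ a local parameter at $x$. If $x$ lies in $S$, we take for $t$ the reduction of the coordinate chosen above. Write $w=t^{e_x}u$, where $u$ generates $L$ at $x$. Applying the Leibniz rule to $u=t^{-e_x}w$, we get
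\[\theta_nu=\binom{-e_x}{n}u\qquad\text{for }n<p^m.\]
If $x\in\XX_\kappa$, then $\theta_nu\in t^nL$, so these binomial coefficients vanish modulo $p$ for $0<n<p^m$. By lemma \ref{lem:binomial}, $e_x\equiv0\pmod{p^m}$. If $x=s\in S$, then \eqref{eq:eigen} and the same lemma give $e_s\equiv-\beta_s\pmod{p^m}$. Therefore
\[\deg L=\sum_xe_x\equiv-\sum_{s\in S}\beta_s\pmod{p^m\Z_p}.\]
Neither end of this congruence depends on $m$. So the two ends are equal in $k_\pp$, and hence in $k$.
\end{proof}

\subsection{Stable subspaces}

We return to a base $X$ of any dimension.

\begin{lemma}\label{lem:stable}
Let $W$ be a construction. For almost all iterative $\pp$, every $G_\pp$-stable subspace of $W(V_\kappa)$ is stable under $\GG(\kappa)$.
\end{lemma}
\begin{proof}
A subspace $U$ of dimension $j$ has the same stabilizer as the line $\bigwedge^jU$. Replacing $W$ by its finitely many exterior powers, it is enough to treat lines.

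Suppose first that $X$ is a curve. Choose a logarithmic extension $\bar\EE$ of $W(\MM)$ as in the previous subsection, and let $\Delta$ be the corresponding finite set. The line subbundles of $\bar\EE$ with degree in $\Delta$, on the geometric fibres of $\bar\XX$, are parametrized by a scheme $Q$ of finite type over $O$, which is open in a finite union of Quot schemes. Let $Z\subset Q$ be the set of those subbundles that are stable under $\nabla$ but whose fibre at $x_0$ is not stable under $\GG$. This set is constructible. It has no $\bar k$-point, because the fibre of a subconnection is $G$-stable. By Chevalley's theorem, the image of $Z$ in $\Spec O$ is a finite set of primes.

Let $\pp$ be an iterative prime outside this set. By fact \ref{fact:galois}, a $G_\pp$-stable line in $W(V_\kappa)$ is the fibre of a $\DD$-submodule of $W(\MM)_\kappa$ of rank one. Its saturation in $\bar\EE_\kappa$ is stable under $\nabla$, and has degree in $\Delta$ by lemma \ref{lem:degree}. It defines a point of $Q$ that is not in $Z$, so the line is stable under $\GG(\kappa)$.

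Suppose now that $\dim X\geq2$. The pullback of $M$ to any smooth curve over $\bar k$ has infinitely many iterative primes, so it is regular singular. By the curve criterion for regularity \cite{Deligne}\cite{ABC}, $M$ is regular singular. Thus $G$ is the Zariski closure of the monodromy group, for any complex embedding of $k$.

Blow up $x_0$, embed the result in a projective space, and let $C$ be a general linear section of dimension one, defined over $\bar k$. It is a smooth connected curve, and it meets the exceptional divisor. By the Lefschetz theorem for quasi-projective varieties \cite{GM}, the resulting map $f\colon C\to X$ is surjective on fundamental groups. Hence, taking a base point above $x_0$, the connection $f^*M$ has the same Galois group $G$. We may assume that $f$ is defined over $O$. Since $\DD$-submodules pull back to $\DD$-submodules, a $G_\pp$-stable line is stable under the Galois group of the iterative reduction of $f^*M$. The case of curves concludes the proof.
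\end{proof}

\begin{proof}[Proof of theorem \ref{th:limit}]
By another theorem of Chevalley, $G$ is the stabilizer of a line $\ell\subset W(V)$, for some construction $W$. This line is the fibre of a subconnection $L\subset W(M)$. After enlarging $N$, we may assume that $L$ extends to a subbundle $\LL$ of $W(\MM)$ and that $\GG$ is the stabilizer of the fibre of $\LL$ at $x_0$. Let $\pp$ be iterative. Over $O_\pp$, both $L$ and $W(\MM)$ are stable under $\DD$, and so is their intersection $\LL$. Thus $G_\pp$ stabilizes the fibre of $\LL_\kappa$, which means that $G_\pp\subset\GG(\kappa)$.

For the second assertion, let $\GL(V)$ act on the polynomials of degree at most $d$ on $\End(V)$ by $(g\cdot P)(x)=P(xg)$. In every characteristic this representation is given by the construction
\[W_d(V)=\bigoplus_{j\leq d}\Sym^j(V^{\oplus r}).\]
The subspace $I\subset W_d(V_\kappa)$ of the polynomials that vanish on $G_\pp$ is stable under $G_\pp$. By lemma \ref{lem:stable}, for almost all iterative $\pp$ it is stable under $\GG(\kappa)$. Then, for $P\in I$ and $g\in\GG(\kappa)$, the polynomial $g\cdot P$ lies in $I$. Since $1\in G_\pp$, we get $P(g)=(g\cdot P)(1)=0$.
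\end{proof}

\section{The conjecture}\label{Section:Conjecture}

\subsection{Finite groups and group laws}

The conjecture of Matzat and van der Put is contained in the last sentence of the following theorem.

\begin{theorem}\label{th:conjecture}
Let $M$ be an integrable connection on a smooth, geometrically connected, quasi-projective variety over a number field, and let $G$ be its differential Galois group.
\begin{enumerate}[(i)]
\item For every $d$ there is a finite set of primes $\Sigma$ with the following property. If some iterative prime $\pp\notin\Sigma$ has $|G_\pp|\leq d$, then $G$ is finite and $G\cong G_\pp$.
\item If $G$ is finite, then almost all primes are iterative and satisfy $G_\pp\cong G$.
\end{enumerate}
In particular, if infinitely many primes are iterative with $G_\pp$ isomorphic to a fixed finite group, then $G$ is isomorphic to that group.
\end{theorem}
\begin{proof}
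(i) Choose $\Sigma$ so that, for $\pp\notin\Sigma$, the conclusion of theorem \ref{th:limit} holds whenever $\pp$ is iterative, $\dim\GG_\kappa=\dim G$, and $\GG(\kappa)\cong G(\bar k)$ in case $G$ is finite. Suppose that $|G_\pp|\leq d$, and let $g$ be a matrix outside $G_\pp$. For each $h\in G_\pp$ choose an affine linear form that vanishes at $h$ but not at $g$. The product of these forms has degree at most $d$, and it vanishes on $G_\pp$ but not at $g$. So $g\notin\GG(\kappa)$. This shows that $\GG(\kappa)=G_\pp$, and (i) follows.

(ii) After enlarging $k$ and $N$, there is a finite \'etale cover of $\XX$ on which $\MM$ has a horizontal basis. Differential operators lift to this cover, and they preserve the pullback of $\MM$ there. Hence they preserve $\MM$, and almost all primes are iterative. For almost all of them $G_\pp\subset\GG(\kappa)$ has order at most $|G|$, so (i) applies with $d=|G|$.
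\end{proof}

Theorem \ref{th:limit} also says something when the orders are unbounded. Recall that a \textbf{law} of a group is a nontrivial element $w(x_1,\dots,x_n)$ of a free group that takes the value $1$ on every $n$-tuple from the group.

\begin{corollary}\label{cor:laws}
Suppose that, for infinitely many iterative primes, $G_\pp$ is solvable or is finite of order prime to $p$. More generally, suppose that infinitely many of the groups $G_\pp$ have a common law. Then $G^0$ is solvable. If, in addition, almost all primes are iterative, then $G$ is finite.
\end{corollary}
\begin{proof}
By Zassenhaus's theorem, the derived length of a solvable subgroup of $\GL_r(\kappa)$ is bounded in terms of $r$. By Jordan's theorem, a finite subgroup of order prime to $p$ has an abelian normal subgroup of index at most some $J=J(r)$, so it satisfies the law $[x^{J!},y^{J!}]$. Thus in every case we have a common law $w$.

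After clearing determinants, the condition $w(x_1,\dots,x_n)=1$ is a system of polynomial equations of degree at most some $d$ in each $x_i$. Applying theorem \ref{th:limit} to one variable at a time, we see that $w$ is a law of $\GG(\kappa)$ for infinitely many $\pp$. So it is a law of the algebraic group $G$. If $G^0$ were not solvable, then $G(\bar k)$ would contain a group isogenous to $\mathrm{SL}_2(\bar k)$, and hence a nonabelian free group, which has no law. The last assertion follows from fact \ref{fact:bost}.
\end{proof}

\subsection{A different lattice at each prime}

Definition \ref{def:iterative} reduces one fixed equation modulo all the primes. One could also allow a change of basis that depends on $\pp$. The reduction then depends on the basis, and theorem \ref{th:limit} does not apply to it. We now check that the conjecture survives this wider reading.

Let $X$ be a curve with function field $K$, and let $M_K$ be the generic fibre of $M$.

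\begin{definition}
A \textbf{stable lattice} at $\pp$ is an $R_\pp$-lattice $\Lambda\subset M_K$ that is preserved by all the $\dd^{(n)}$. We denote by $G_\Lambda$ the Galois group of the iterative module $\Lambda/\varpi\Lambda$ over $\kappa(\XX_\kappa)$.
\end{definition}

\begin{theorem}\label{th:lattices}
Suppose that $M$ has a stable lattice at almost all primes, and that at infinitely many primes it has one with $|G_\Lambda|\leq d$. Then $G$ is finite, and $G_\Lambda\cong G$ for all stable lattices at almost all primes.
\end{theorem}

Any two lattices are commensurable. So, if there is a stable lattice at $\pp$, then there is $c$ such that all the operators $\varpi^c\dd^{(n)}$ preserve $\MM\otimes R_\pp$. Stable lattices induce stable lattices in subquotients. At almost all primes they also pull back to stable lattices along a given finite cover, and this replaces $G_\Lambda$ by a subgroup. We begin with the smallest unipotent case.

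\begin{lemma}\label{lem:unipotent}
Let $Y$ be a smooth projective geometrically connected curve over $k$, and let $E$ be an extension of the trivial connection $\OO_Y$ by itself. If $E$ has a stable lattice at almost all primes, then the extension splits.
\end{lemma}
\begin{proof}
Extend $E$ to an extension $\EE$ on a smooth projective model $\YY$, and fix a prime of $O$ with a stable lattice. Let $e_1$ be the horizontal generator of the subbundle and $e_2$ a local lift of $1$. For $n\geq1$ we have $\dd^{(n)}e_2=c_ne_1$, and the $c_n$ are bounded at $\pp$. Let $m\geq0$ be minimal such that $\varpi^mc_n\in R_\pp$ for all $n$. We claim that $m=0$.

Suppose that $m\geq1$. By \eqref{eq:normal}, the bundle $\EE+\varpi^{-m}\OO e_1$ is stable under $\DD$. Its reduction $F$ is an extension of $\OO$ by $\OO$ in the category of $\DD$-modules on $\YY_\kappa$. Two local lifts $e_2$ differ by a section of $\OO e_1$, so they have the same image in $F$. These images define a global section $\sigma$, which splits $F$ as an extension of vector bundles.

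Each descent $F_j$ given by fact \ref{fact:galois} is an extension of $\OO^{p^j}$ by itself. Identifying $\OO^{p^j}$ with $\OO$, we obtain classes $\xi_j\in H^1(\YY_\kappa,\OO)$ with $\xi_0=0$ and $\Fr(\xi_{j+1})=\xi_j$. All of them lie in the intersection of the images of the powers of $\Fr$. Frobenius is injective on this intersection, since $H^1(\YY_\kappa,\OO)$ has finite dimension. So every $\xi_j$ vanishes. Then $H^0(F_j)\subset H^0(F)$ are both of dimension two, and $\sigma$ is a section of every $F_j$. That is, $\dd^{(n)}\sigma=0$ for all $n\geq1$. This says that $\varpi^{m-1}c_n\in R_\pp$ for all $n$, against the choice of $m$.

Thus almost all primes are iterative for $E$. The Galois group of $E$ is a subgroup of $\mathbb{G}_a$, and it is finite by fact \ref{fact:bost}. Hence it is trivial.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:lattices}]
To prove that $G$ is finite we may replace $X$ by finite covers.

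(\emph{Removing the singularities}) Let $\pp$ have a stable lattice. For $j$ large, $\nabla(\dd)^{pj}=(pj)!\,\dd^{(pj)}$ is zero on $\MM_\kappa$, so the $p$-curvature is nilpotent. By fact \ref{fact:katz}, $M$ is regular singular with rational exponents. Choose a logarithmic extension in which no two exponents at a point differ by a nonzero integer, and a large prime $\pp$ with a stable lattice. As in the proof of lemma \ref{lem:degree}, the operators $\varpi^c\theta_n$ preserve $\bar\MM$, so the matrices $\binom{\Res_s}{n}$ are bounded at $\pp$.

If $\Res_s$ had a nontrivial Jordan block with eigenvalue $\alpha$, then the numbers $\frac{d}{d\alpha}\binom{\alpha}{n}$ would be bounded. They are the coefficients of $(1+z)^\alpha\log(1+z)$. Since $(1+z)^{-\alpha}\in\Z_p[[z]]$, the coefficients of $\log(1+z)$ would be bounded too, which is absurd. So the residues are semisimple, and the local monodromies have finite order. Passing to a sufficiently ramified cover, we may assume that $X$ is projective and that $M$ has no singularities.

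(\emph{Trivializing the reductions}) Given a stable lattice $\Lambda$, let $\LL$ be the sheaf on $\XX\otimes O_\pp$ formed by the local sections of $M$ that belong to $\Lambda$. It is a reflexive coherent sheaf on a regular surface, so it is a vector bundle, and it is stable under $\DD$. If $|G_\Lambda|\leq d$, then $\LL_\kappa$ becomes trivial on an \'etale cover of $\XX_\kappa$ of degree at most $d$, by fact \ref{fact:galois}. Such a cover lifts to characteristic zero \cite[Expos\'e X]{SGA}, and $X_{\bar k}$ has only finitely many \'etale covers of degree at most $d$. Replace $X$ by one connected \'etale cover that dominates them all. We may then assume that, at infinitely many primes, there is a stable lattice with $G_\Lambda$ trivial.

(\emph{Finiteness}) At such a prime $\LL_\kappa$ is a trivial $\DD$-module. Multiplying $\Lambda$ by a power of $\varpi$, we may assume that $\LL\subset\MM$ and $\LL\not\subset\varpi\MM$. We get a nonzero horizontal map $\LL_\kappa\to\MM_\kappa$, and so a nonzero global horizontal section of $\MM_\kappa$. The global horizontal sections form the kernel of
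\[\nabla\colon H^0(\XX,\MM)\to H^0(\XX,\MM\otimes\Omega^1),\]
and the formation of this kernel commutes with reduction at almost all primes. Therefore $M$ has a nonzero global horizontal section.

The image of $\Lambda$ in the quotient $M/\OO_X$ is a stable lattice. Its reduction is a quotient of a trivial iterative module, and so it is trivial. By induction on the rank, $M$ is an iterated extension of trivial connections. If it were not trivial, it would have a subquotient that is a nonsplit extension of $\OO_X$ by itself, contradicting lemma \ref{lem:unipotent}. Hence the original connection has a finite Galois group.

(\emph{The groups $G_\Lambda$}) We go back to the original $X$. Enlarging $k$, let $K'/K$ be the Galois extension with group $G$, regular over $k$, that trivializes $M$. The $k$-space $V'$ of horizontal elements of $M_K\otimes K'$ is a faithful representation of $G$. For almost all $\pp$ we have $p\nmid|G|$, and $R_\pp$ has a unique extension $R'_\pp$ to $K'$, which is unramified and whose residue extension is geometric with group $G$.

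Let $\Lambda$ be a stable lattice at such a prime. Put $\Lambda'=\Lambda\otimes R'_\pp$ and $V_0=\Lambda'\cap V'$. Then $V_0$ is a $G$-stable $O_\pp$-lattice in $V'$, and $V_0/\varpi V_0$ embeds in $\Lambda'/\varpi\Lambda'$ as a space of horizontal elements. Horizontal elements that are linearly independent over the constants are linearly independent. So a basis of $V_0$ reduces to a horizontal basis of $\Lambda'/\varpi\Lambda'$, and $G_\Lambda$ is the image of $G$ in $\GL(V_0/\varpi V_0)$. As $p\nmid|G|$, this image is isomorphic to $G$.
\end{proof}

\section{Leaving the linear world}\label{Section:Nonlinear}

Kolchin's theory replaces the general linear group by an arbitrary algebraic group. Its iterative counterpart, with a logarithmic derivative that takes values in a space of arcs, is due to Moreno \cite{Moreno}. We will see that the conjecture holds in this setting too.

Let $K$ be the function field of a curve over $k$, let $t\in K$ be nonconstant and let $\dd=d/dt$. On any algebraic extension of $K$ we have the Taylor homomorphism
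\[T\colon a\mapsto\sum_{n\geq0}\dd^{(n)}(a)\,\epsilon^n.\]
For almost all $\pp$, the function $t$ is an \'etale coordinate at the generic point of $\XX_\kappa$. Then $T$ maps $R_\pp$ into $R_\pp[[\epsilon]]$, and it is also defined on the separable algebraic extensions of $\kappa(\XX_\kappa)$.

Let $H$ be a connected algebraic group over $k$ with a smooth model $\HH$ over $O$. For $\alpha\in\Lie(H)\otimes K$, consider the logarithmic equation
\begin{equation}\label{eq:log}
\dd y\cdot y^{-1}=\alpha.
\end{equation}
There is a unique arc $Y\in H(K[[\epsilon]])$ with $Y(0)=1$ and $\frac{dY}{d\epsilon}\cdot Y^{-1}=T(\alpha)$. Equation \eqref{eq:log} is equivalent to $T(y)\cdot y^{-1}=Y$.

\begin{definition}
A prime $\pp$ is \textbf{iterative} for \eqref{eq:log} if $Y\in\HH(R_\pp[[\epsilon]])$. If $Y_\pp$ denotes the reduction of $Y$, then the \textbf{reduced equation} is the iterative logarithmic equation $T(y)\cdot y^{-1}=Y_\pp$ over $\kappa(\XX_\kappa)$.
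\end{definition}

For $H=\GL_r$ we have $Y=\sum_nA_n\epsilon^n$, and we recover definition \ref{def:iterative}. Two solutions of the reduced equation differ by right translation by an element of $\HH(\kappa)$. So a separably algebraic solution generates a Galois extension of $\kappa(\XX_\kappa)$, which does not depend on the solution, and whose group embeds in $\HH(\kappa)$. We call this group the Galois group of the reduced equation. The same remarks apply to \eqref{eq:log} over $\bar kK$.

\begin{theorem}\label{th:nonlinear}
Suppose that almost all primes are iterative for \eqref{eq:log}, and that for infinitely many of them the reduced equation has a solution in a separable extension of degree at most $d$. Then \eqref{eq:log} has an algebraic solution. Furthermore, for almost all $\pp$ the reduced equation has a separably algebraic solution, and its Galois group is isomorphic to that of \eqref{eq:log}.
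\end{theorem}
\begin{proof}
Let $Z$ be the centre of $H$. The quotient $H/Z$ is affine \cite{Rosenlicht}, so there is a representation $\rho\colon H\to\GL_r$ with kernel $Z$. The linear system $\dd u=d\rho(\alpha)u$ has the arc $\rho(Y)$, so almost all primes are iterative for it. If $y$ solves the reduced equation, then $\rho(y)$ is a fundamental matrix for the iterative reduction of this system. Hence $|G_\pp|\leq d$ for infinitely many $\pp$. By theorem \ref{th:conjecture}, the system has a fundamental matrix $u$ with algebraic entries.

Choose a place at which $\alpha$ and $u$ are regular, $u$ is invertible and $t$ is an \'etale coordinate. Normalize $u$ to be the identity there. Its expansion at that place is the image under $\rho$ of a formal solution of \eqref{eq:log}, so $u$ is a point of $\rho(H)$. Write $u=\rho(y_1)$, with $y_1\in H(K')$ for some finite extension $K'$ of $K$.

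The substitution $y=y_1z$ turns \eqref{eq:log} into a logarithmic equation over $K'$ with the arc
\[Y'=T(y_1)^{-1}\cdot Y\cdot y_1.\]
We have $\rho(Y')=1$ and $Y'(0)=1$, so this is an equation on the commutative group $Z^0$. Since $y_1$ and $T(y_1)$ are integral at almost all primes, so is $Y'$.

Let $X'$ be a smooth curve with function field $K'$. The new equation is a connection on the trivial $Z^0$-bundle over an open subset of $X'$. The horizontal lift $\delta$ of $\dd$ has the formal flow $(x,z)\mapsto(T(x),Y'\cdot z)$. At almost all primes this flow is integral, so the operators $\delta^n/n!$ are integral and $\delta^p\equiv0\pmod\pp$. In other words, almost all $p$-curvatures vanish. By fact \ref{fact:bost} there is an algebraic solution $z$, and $y=y_1z$ is an algebraic solution of \eqref{eq:log}.

Let $\Gamma\subset H(\bar k)$ be the Galois group of $\bar kK(y)$ over $\bar kK$, so that the conjugates of $y$ are the points $y\cdot\gamma$ with $\gamma\in\Gamma$. For almost all $\pp$, the corresponding cover of curves reduces to a geometrically connected, generically \'etale cover with group $\Gamma$. On it, $y$ reduces to a solution of the reduced equation, and the points $y\cdot\gamma$ remain distinct. So this solution generates the function field of the reduced cover, and the Galois group of the reduced equation is $\Gamma$.
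\end{proof}

When $H$ is affine, theorem \ref{th:conjecture} shows that infinitely many iterative primes with bounded groups are enough. We do not know whether the same is true when $H$ is an abelian variety.

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in: Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

\bibitem{ABC} Y.~Andr\'e, F.~Baldassarri and M.~Cailotto, \emph{De Rham cohomology of differential modules on algebraic varieties}, second edition, Progress in Mathematics 189, Birkh\"auser, 2020.

\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem{Chud} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, in: Number theory (New York, 1983--84), Lecture Notes in Mathematics 1135, Springer, 1985, 52--100.

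\bibitem{Deligne} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Mathematics 163, Springer, 1970.

\bibitem{dS1} J.~P.~dos Santos, \emph{Fundamental group schemes for stratified sheaves}, J. Algebra 317 (2007), 691--713.

\bibitem{dS2} J.~P.~dos Santos, \emph{The behaviour of the differential Galois group on the generic and special fibres: a Tannakian approach}, J. Reine Angew. Math. 637 (2009), 63--98.

\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~Sullivan, \emph{An introduction to $G$-functions}, Annals of Mathematics Studies 133, Princeton University Press, 1994.

\bibitem{EK} H.~Esnault and M.~Kisin, \emph{$D$-modules and finite monodromy}, Selecta Math. 24 (2018), 145--155.

\bibitem{Gieseker} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 1--31.

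\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Mathematics 224, Springer, 1971.

\bibitem{Hrushovski} E.~Hrushovski, \emph{Computing the Galois group of a linear differential equation}, Banach Center Publ. 58 (2002), 97--138.

\bibitem{Katz1} N.~M.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{Katz2} N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem{Katz3} N.~M.~Katz, \emph{A conjecture in the arithmetic theory of differential equations}, Bull. Soc. Math. France 110 (1982), 203--239.

\bibitem{Kindler} L.~Kindler, \emph{Regular singular stratified bundles and tame ramification}, Trans. Amer. Math. Soc. 367 (2015), 6461--6485.

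\bibitem{MvdP} B.~H.~Matzat and M.~van der Put, \emph{Iterative differential equations and the Abhyankar conjecture}, J. Reine Angew. Math. 557 (2003), 1--52.

\bibitem{Moreno} J.~Moreno, \emph{Iterative differential Galois theory in positive characteristic: a model theoretic approach}, J. Symbolic Logic 76 (2011), 125--142.

\bibitem{vdPS} M.~van der Put and M.~F.~Singer, \emph{Galois theory of linear differential equations}, Grundlehren der mathematischen Wissenschaften 328, Springer, 2003.

\bibitem{Rosenlicht} M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956), 401--443.

\end{thebibliography}

\end{document}
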